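\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fpt}{fpt}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
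\newtheorem*{cln}{Claim}
\numberwithin{equation}{section}

\title{Varieties with nef anti-canonical divisor that is big modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nef anti-log canonical divisor of a projective log canonical pair is big if its reductions modulo $p$ are big. This extends a theorem of Cascini, Kawakami and Takagi from smooth threefolds to every dimension, and it removes their assumption of global $F$-regularity. We also treat cases of the conjecture of Schwede and Smith in which the anti-canonical divisor is not nef.
\end{abstract}

\maketitle

\section{Introduction}

Globally $F$-regular varieties are projective varieties of positive characteristic on which the Frobenius morphism splits along every effective divisor. They are closely related to varieties \textit{of Fano type}, namely normal projective varieties $X$ carrying a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. Schwede and Smith \cite{SS10} showed that a globally $F$-regular variety is of Fano type. They also showed that a variety of Fano type in characteristic zero is \textit{of globally $F$-regular type}, which means that almost all of its reductions are globally $F$-regular. They asked about the converse.

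\begin{conj}[{\cite[Question 7.1]{SS10}}]\label{conj}
A projective variety of globally $F$-regular type is of Fano type.
\end{conj}

This is known for surfaces (\cite{GT16}, \cite{HP15}, \cite{Oka17}), for Mori dream spaces \cite{GOST15}, and when the $F$-signatures of the reductions of a cone over the variety are bounded away from zero \cite{AA26}. Cascini, Kawakami and Takagi \cite{CKT24} proved it for smooth threefolds with nef anti-canonical divisor.

When $-K_X$ is nef, one has to prove that it is big, and one knows that it is big modulo $p$. It is left open in \cite[Introduction]{CKT24} whether this information alone is enough. For an arbitrary divisor it is not: a nef divisor which is not big can become big, and lose its nefness, modulo infinitely many primes \cite[Section 4]{CKT24}. Nefness can even be lost modulo almost all primes \cite[Section 8]{Lan15}. It is preserved if the stable base locus has dimension at most one (\cite{Kee20}, \cite[Lemma 5.2]{CKT24}), but a nef anti-canonical divisor is not known to have any effective multiple in general.

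Our first result is a criterion that does not involve sections. Below, varieties are defined over an algebraically closed field $k$ of characteristic zero. We fix a model over a finitely generated subring $A\subset k$, and a subscript $\mu$ denotes the geometric fiber over a closed point $\mu\in\Spec A$.

\begin{theo}\label{thmA}
Let $(X,\Delta)$ be a projective log canonical pair and let $D$ be a nef $\Q$-Cartier $\Q$-divisor on $X$. Suppose that $cD-(K_X+\Delta)$ is nef for some $c\ge 0$. Then $D_\mu$ is nef for all closed points $\mu$ in a dense open subset of $\Spec A$.
\end{theo}

No Frobenius splitting of $X_\mu$ is assumed. The theorem applies to every nef divisor on a log canonical Calabi--Yau pair, and to $D=\pm(K_X+\Delta)$ when this is nef. It yields our main theorem.

\begin{theo}\label{thmB}
Let $(X,\Delta)$ be a projective log canonical pair of any dimension with $-(K_X+\Delta)$ nef. There is a dense open subset $U\subset\Spec A$ such that the following are equivalent:
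\begin{enumerate}[label=$(\arabic*)$]
\item $-(K_X+\Delta)$ is big;
\item $-(K_{X_\mu}+\Delta_\mu)$ is big for one closed point $\mu\in U$.
\end{enumerate}
In particular, a normal projective variety $X$ with $-K_X$ nef and $\Q$-Cartier is a klt weak Fano variety if $X_\mu$ is of Fano type, for instance globally $F$-regular, for a dense set of closed points $\mu$.
\end{theo}

Theorem \ref{thmA} also applies when $-K_X$ is not nef. A \textit{birational Zariski decomposition} of $-K_X$ is a resolution $f\colon Y\to X$ on which Nakayama's decomposition $f^*(-K_X)=P+N$ has nef positive part $P$. We always take $\Supp N\cup\Exc f$ to be a simple normal crossing divisor. Such a decomposition exists on every $\Q$-Gorenstein variety of Fano type \cite{BCHM10}. We write $\nu$ for the numerical dimension of a nef divisor.

\begin{theo}\label{thmC}
Let $X$ be a normal $\Q$-Gorenstein projective variety such that $-K_X$ has a birational Zariski decomposition $P+N$. Then $X$ is of Fano type in each of the following cases.
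\begin{enumerate}[label=$(\arabic*)$]
\item $X_\mu$ is of Fano type for a dense set of closed points $\mu$, and $\nu(P|_E)<\nu(P)$ for every component $E$ of $N$ whose coefficient is at least its log discrepancy over $X$. The second condition is automatic if $-K_X$ is big.
\item $X_\mu$ is globally $F$-regular for a dense set of closed points $\mu$, and $\dim X\le 3$.
\end{enumerate}
\end{theo}

We do not settle Conjecture \ref{conj} in general; see Remark \ref{rem:open}.

The proof of Theorem \ref{thmA} alternates between the two characteristics. In characteristic $p$ we use Frobenius adjunction and bend-and-break, following the method of Cascini, Tanaka and Xu \cite{CTX15}. This shows that if both $mD+K$ and $mD-K$ are pseudo-effective, then a failure of nefness takes place on a subvariety of bounded degree along which $D$ can be made singular. In characteristic zero we use this subvariety to cut down log canonical centers, in the manner of Angehrn and Siu \cite{AS95}. The two steps are linked by Proposition \ref{prop:base}: each center maps rationally onto a variety on which $mD\pm K$ are pseudo-effective. The first of these two properties comes from a $D$-trivial minimal model program, as in \cite{LP20}, and the second from weak positivity. We also use the recent uniform bound for $F$-signatures of \cite{AA26} and \cite{LuP26}.

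\section{Preliminaries}

\subsection{Notation and terminology}

We follow \cite{KM98}, with these conventions.
\begin{enumerate}
\item A \textit{pair} $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier. Its non-lc and non-klt loci are $\Nlc(X,\Delta)$ and $\Nklt(X,\Delta)$. An \textit{lc center} is the center of a divisor of log discrepancy zero, provided that it is not contained in $\Nlc(X,\Delta)$.
\item We often use the same symbol for a $\Q$-Cartier divisor and its pullbacks.
\item For a pseudo-effective $\R$-divisor $M$ on a smooth projective variety, $N_\sigma(M)=\sum_E\sigma_E(M)E$ is the negative part of Nakayama's decomposition \cite[Chapter III]{Nak04}. Each $\sigma_E$ is subadditive and lower semicontinuous. A birational Zariski decomposition $f^*(-K_X)=P+N$ pulls back to one on every higher model. Moreover, $N_\sigma(aP+F)=F$ for all $a>0$ and all effective $F$ supported on $\Supp N\cup\Exc f$; see \cite[III, \S\S1 and 5]{Nak04}.
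\end{enumerate}

\begin{lem}\label{lem:mmp}
Let $Y$ be a $\Q$-factorial klt projective variety in characteristic zero, $D$ a nef Cartier divisor on $Y$, and $m>2\dim Y$. There are a birational contraction $Y\dashrightarrow Y'$ to a $\Q$-factorial klt projective variety and a nef Cartier divisor $D'$ on $Y'$, with the same pullback as $D$ to a common resolution, such that the following hold.
\begin{enumerate}[label=$(\arabic*)$]
\item If $K_Y+mD$ is not pseudo-effective, then $D'$ is the pullback of a nef Cartier divisor under a contraction of $Y'$ onto a $\Q$-factorial klt variety of smaller dimension.
\item If $Y$ is smooth and $K_Y+mD$ is pseudo-effective, then every component of $N_\sigma(K_Y+mD)$ is contracted.
\end{enumerate}
\end{lem}

\begin{proof}
Take a sufficiently small ample $\Q$-divisor $\Theta\ge0$ with $(Y,\Theta)$ klt. By \cite{BCHM10}, a $(K_Y+\Theta+mD)$-MMP with scaling ends with a Mori fiber space in case (1), and with a minimal model in case (2). As long as $D$ is nef and Cartier, each extremal ray contains a curve $C$ with
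\[
0\le mD\cdot C<-(K+\Theta)\cdot C\le2\dim Y.
\]
Hence $D\cdot C=0$, and $D$ descends to a nef Cartier divisor by \cite[Theorem 3.7]{KM98}. In case (2) the contracted divisors are the components of $N_\sigma(K_Y+\Theta+mD)$. This has the same support as $N_\sigma(K_Y+mD)$, since $\Theta$ is small.
\end{proof}

\subsection{Reduction modulo $p$}

We have to pass to limits of subvarieties that depend on $p$, and ultraproducts are convenient for this purpose (cf.~\cite{Sch05}). Let $\Omega$ be the ultraproduct of algebraically closed fields $k_\lambda$ along an ultrafilter. It is algebraically closed, and we always assume that it has characteristic zero. The phrase ``almost all $\lambda$'' and limits in $\lambda$ refer to the ultrafilter.

Finitely many varieties, morphisms and divisors over $\Omega$ have a model over a finitely generated subring $A'\subset\Omega$. The inclusion is induced by homomorphisms $A'\to k_\lambda$, defined for almost all $\lambda$. Base change gives objects over $k_\lambda$, denoted by a subscript $\lambda$. We use two principles.
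\begin{itemize}
\item A property of the geometric fibers over a dense open subset of $\Spec A'$ holds for almost all $\lambda$. This applies to smoothness, normality, surjectivity, ampleness, semi-ampleness, intersection numbers, discrepancies on a fixed resolution, and the base locus of a fixed divisor.
\item If $Y$ is projective over $\Omega$ and $Z_\lambda\subset Y_\lambda$ are subvarieties of bounded degree, then they come from a subvariety $Z\subset Y$. Indeed, they have finitely many Hilbert polynomials, so they define an $\Omega$-point of a Hilbert scheme.
\end{itemize}

\begin{lem}\label{lem:psef}
Let $M$ and $H$ be $\Q$-Cartier $\Q$-divisors on a normal projective variety $Y$ over $\Omega$.
\begin{enumerate}[label=$(\arabic*)$]
\item If $M$ is pseudo-effective, then so is $M_\lambda$ for almost all $\lambda$.
\item If $M_\lambda+\eps_\lambda H_\lambda$ is pseudo-effective for almost all $\lambda$, where $\eps_\lambda\to0$, then $M$ is pseudo-effective.
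\end{enumerate}
\end{lem}

\begin{proof}
For (1), take a flat model with geometrically integral fibers. By upper semicontinuity of $h^0$, the sum of $M$ and any ample $\Q$-divisor of the model is big on every fiber. For (2), suppose that $M$ is not pseudo-effective. By \cite[Theorem 2.2]{BDPP13}, it is negative on a complete intersection of ample divisors on some birational model. The same then holds for $M_\lambda+\eps_\lambda H_\lambda$ for almost all $\lambda$, a contradiction.
\end{proof}

We call $\Omega$ \textit{arithmetic} if each $k_\lambda$ is an algebraic closure of a finite field. A dense set $S$ of closed points of $\Spec A$ gives an arithmetic field containing $A$: take the algebraic closures of the residue fields, and an ultrafilter on $S$ containing $S\cap U$ for every dense open set $U$.

\begin{defn}
Let $Z$ be a projective scheme over an arithmetic field, equipped with a line bundle $D$. We call $Z$ \textit{good} if $D_\lambda$ is nef on $Z_\lambda$ for almost all $\lambda$, and \textit{bad} otherwise.
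\end{defn}

A bad scheme has a bad irreducible component. If $Z'\to Z$ is a morphism and $Z'$ carries the pullback of $D$, then $Z'$ is bad if and only if its image is bad.

Let $\Omega^*$ be the ultrapower of an arithmetic field $\Omega$ along a nonprincipal ultrafilter on $\N$. A scheme $Z$ over $\Omega^*$ gives schemes $Z_i$ over $\Omega$ for almost all $i\in\N$. The field $\Omega^*$ is itself arithmetic, with index set the pairs $(i,\lambda)$. With this structure, $Z$ is bad if and only if $Z_i$ is bad for almost all $i$.

\subsection{$F$-singularities}

Let $(R,\m)$ be the local ring of a normal variety at a closed point $x$ in characteristic $p$, and assume that $R$ is $F$-pure. For $0\ne u\in\m$, let $\nu_e(u)$ be the largest $j$ such that some $R$-linear map $F^e_*R\to R$ sends $u^j$ to a unit. The $F$-pure threshold is $\fpt(u)=\lim\nu_e(u)/p^e$. If $r\Delta=\operatorname{div}(u)$ near $x$, we put $\fpt_x(\Delta)=r\fpt(u)$. If $x\notin\Supp\Delta$, we put $\fpt_x(\Delta)=\infty$.

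We need two facts on the $F$-signature $s(R)$.
\begin{itemize}
\item For a closed klt point in characteristic zero, the $F$-signatures of its reductions over a dense open set are bounded below by a positive constant (\cite[Theorem 1.2(1)]{AA26}, \cite[Main Theorem 2]{LuP26}).
\item If $s(R)>0$, then $\fpt(u)\cdot\lim_j\ord_\m(u^j)/j\ge s(R)$ for all $0\ne u\in\m$. This is the inequality $\alpha_F(R)\ge s(R)$ of \cite[\S1.1]{LuP26}.
\end{itemize}

\begin{lem}\label{lem:uniform}
Let $T$ be a klt projective variety over an arithmetic field and let $f\colon Y\to T$ be a resolution. There is $a>0$ such that the following holds for almost all $\lambda$. The variety $T_\lambda$ is strongly $F$-regular, and if $\Delta\ge0$ is a $\Q$-Cartier divisor on $T_\lambda$ with $\fpt_x(\Delta)\le1$, then $\mult_yf^*\Delta\ge a$ at every closed point $y$ over $x$.
\end{lem}

\begin{proof}
Let $s_\lambda$ be the infimum of the $F$-signatures of $T_\lambda$ at closed points. Choose $x_\lambda$ whose $F$-signature is at most $s_\lambda+1/\operatorname{char}k_\lambda$. These points come from a point of $T$. The first fact therefore gives $a>0$ with $s_\lambda\ge a$ for almost all $\lambda$. Since $\ord_y$ is a valuation that is at least $1$ on $\m_x$, the second fact gives $\fpt_x(\Delta)\cdot\mult_yf^*\Delta\ge a$.
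\end{proof}

We also use standard properties of test ideals.

\begin{prop}[\cite{Mus13}, \cite{Sch14}]\label{prop:tau}
Let $Y$ be a smooth projective variety of dimension $d$ over an algebraically closed field of characteristic $p$, and let $G\ge0$ be a $\Q$-divisor.
\begin{enumerate}[label=$(\arabic*)$]
\item The test ideal $\tau(G)$ is trivial at every point where $G$ has multiplicity less than $1$. It is nontrivial at every point where $G$ has multiplicity at least $d$.
\item If $H$ is very ample and $L$ is Cartier with $L-G$ ample, then $\tau(G)\otimes\sO_Y(K_Y+L+dH)$ is globally generated.
\end{enumerate}
\end{prop}

Finally, a normal projective variety $X$ of characteristic $p$ is \textit{globally $F$-regular} if, for every effective divisor $B$, the map $\sO_X\to F^e_*\sO_X(B)$ splits for some $e\ge1$, and then for arbitrarily large $e$. Such a variety is of Fano type \cite[Theorem 4.3]{SS10}. The property passes to the targets of birational contractions and of contraction morphisms (cf.~\cite[Lemma 2.14]{GOST15}).

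\section{Nef thresholds in positive characteristic}

In this section we locate the failure of nefness on a variety where $mD\pm K$ are pseudo-effective.

Let $L$ be a nef $\R$-Cartier divisor. By \cite[Theorem 1.4]{Bir17}, the augmented base locus $\mathbf B_+(L)$ is the union of the positive-dimensional subvarieties on which $L$ is not big. In particular, every irreducible component $V$ of $\mathbf B_+(L)$ satisfies $\dim V>0$ and $L^{\dim V}\cdot V=0$.

\begin{lem}\label{lem:length}
Let $T$ be a strongly $F$-regular $\Q$-Gorenstein projective variety of dimension $d$ over an algebraically closed field of characteristic $p$. Let $D$ be a Cartier divisor which is not nef, $H$ an ample Cartier divisor, and $t>0$ the least real number such that $L=D+tH$ is nef. Let $V$ be an irreducible component of $\mathbf B_+(L)$. Suppose that $\Delta\ge0$ satisfies
\[
K_T+\Delta\sim_\Q mD+\eps H,\qquad m\ge2d+2,\quad \eps\le t.
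\]
Then $\fpt_x(\Delta)\le1$ for every closed point $x\in V$.
\end{lem}

\begin{proof}
Suppose that $\fpt_x(\Delta)>1$ for some $x\in V$. Let $\bar V$ be the normalization of $V$.

\textbf{Step 1 (Adjunction).} We find $c\ge0$ such that
\begin{equation}\label{eq:adj}
-K_{\bar V}\cdot C\ \ge\ -(K_T+\Delta)\cdot C-cL\cdot C
\end{equation}
for every general complete intersection curve $C$ of very ample divisors on $\bar V$. If $V=T$, then $c=0$ works, so assume that $V\ne T$.

Let $(R,\m)$ be the local ring of $T$ at the generic point of $V$. Choose a small $\delta>0$ with $t-\delta\in\Q$, and $l>0$, such that $l(L-\delta H)$ is Cartier with base locus $\mathbf B_+(L)$. Let $s_1,\dots,s_h$ be a basis of its sections. They generate an ideal $\mathfrak b\subset R$ with $\m^{n_0}\subset\mathfrak b\subset\m$ for some $n_0$. Choose $r$ such that $rK_T$ and $r\Delta$ are Cartier, and let $u$ be the section defining $r\Delta$. Choose $b$ such that $I_V\otimes\sO_T(bH)$ and $\sO_T(iK_T+bH)$, for $1\le i\le r$, are globally generated.

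Let $q=p^e$ be large and put $j=\lceil q/r\rceil$. Since $\fpt_x(\Delta)>1$, some map $F^e_*R\to R$ sends $u^j$ to a unit. By duality,
\[
\mathcal Hom\bigl(F^e_*\sO_T(-jrK_T-bH),\sO_T\bigr)\cong F^e_*\sO_T\bigl((1-q+jr)K_T+bH\bigr).
\]
By the choice of $b$, this sheaf is generated over $F^e_*\sO_T$ by its global sections. Premultiplying a suitable section by $u^j$, we obtain a map
\[
F^e_*\sO_T\bigl(-jr(K_T+\Delta)-bH\bigr)\longrightarrow\sO_T
\]
which is surjective at the generic point of $V$.

Premultiply this map by a monomial in $s_1,\dots,s_h$ of the largest degree $\alpha$ for which surjectivity at that point is retained. Then $\alpha\le hq$, and the new map sends $F^e_*\mathfrak b$ into $\m$. Next premultiply by a product of sections of $I_V\otimes\sO_T(bH)$, with the largest number $\beta$ of factors for which surjectivity is retained. Then $\beta<n_0$. We obtain a map $F^e_*\sO_T(-M)\to\sO_T$, where
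\[
M=jr(K_T+\Delta)+\alpha l(L-\delta H)+(\beta+1)bH.
\]
At the generic point of $V$ it is surjective and sends $F^e_*\m$ into $\m$. Hence it induces a nonzero map $F^e_*\sO_V(-M)\to\sO_V$.

Fix a nonzero section of the conductor ideal of $V$ twisted by some $b'H$. Premultiplication by it gives a nonzero map $F^e_*\sO_{\bar V}(-M-b'H)\to\sO_{\bar V}$. Thus $(1-q)K_{\bar V}+M+b'H$ is linearly equivalent to an effective divisor. Intersect with $C$, divide by $q$, and let $q\to\infty$. Since $\alpha l(L-\delta H)\cdot C\le qhl\,L\cdot C$, we get \eqref{eq:adj} with $c=hl$.

\textbf{Step 2 (Bend-and-break).} Let $v=\dim V$ and $L_\eta=L+\eta H$, where $\eta>0$ and $t+\eta\in\Q$. Take $C$ with class proportional to $L_\eta^{v-1}$. It lies in the smooth locus of $\bar V$. Since $L^v=0$ on $\bar V$, we have
\[
L\cdot L_\eta^{v-1}\le L_\eta^v\le v\eta\,H\cdot L_\eta^{v-1}.
\]
Hence $(L\cdot C)/(H\cdot C)\to0$ as $\eta\to0$. By \eqref{eq:adj},
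\[
-K_{\bar V}\cdot C\ge(m-1)tH\cdot C-(m+c)L\cdot C,
\]
and this is positive for small $\eta$. We apply the Miyaoka--Mori theorem \cite[Theorem II.5.8]{Kol96} to the nef divisor $Q=t^{-1}L+tH$. It gives a rational curve $\Gamma\subset\bar V$ with
\[
Q\cdot\Gamma\le2v\,\frac{Q\cdot C}{-K_{\bar V}\cdot C}.
\]
As $\eta\to0$, the upper limit of the right side is at most $2d/(m-1)<1$. So we may assume that $Q\cdot\Gamma<1$. Then $0\le L\cdot\Gamma<t\le tH\cdot\Gamma<1$. It follows that $-1<D\cdot\Gamma<0$, which is impossible for a Cartier divisor.
\end{proof}

We have no bound on the degree of $V$. The next proposition replaces $V$ by a subvariety that comes from characteristic zero.

\begin{prop}\label{prop:bad}
Let $T$ be a klt projective variety of dimension $d$ over an arithmetic field, and let $f\colon Y\to T$ be a resolution. Let $D$ be a nef Cartier divisor on $T$ such that $mD+K_T$ and $mD-K_T$ are pseudo-effective for some integer $m\ge2d+2$. If $T$ is bad, then there are a bad subvariety $Z\subsetneq Y$ and $b>0$ with the following property. For every ample $\Q$-divisor $B$ on $Y$, there is an effective $G\sim_\Q D+B$ with $\mult_ZG\ge b$.
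\end{prop}

\begin{proof}
Fix an ample Cartier divisor $H$ on $T$. For almost all $\lambda$, define $t_\lambda$ and $V_\lambda\subset T_\lambda$ as in Lemma \ref{lem:length}. Since $D+\eps H$ is ample for every $\eps>0$, we have $t_\lambda\to0$. Note that $D_\lambda$ is not nef on $V_\lambda$.

Choose a rational $\eps_\lambda\in(0,t_\lambda]$. By Lemma \ref{lem:psef}(1), there are effective divisors
\[
\Delta_\lambda^{\pm}\sim_\Q mD_\lambda\pm K_{T_\lambda}+\eps_\lambda H_\lambda.
\]
Put $G_\lambda=f^*(\Delta^+_\lambda+\Delta^-_\lambda)\sim_\Q2mD_\lambda+2\eps_\lambda H_\lambda$. We apply Lemmas \ref{lem:length} and \ref{lem:uniform} to $\Delta_\lambda^-$. They show that $G_\lambda$ has multiplicity at least $a$ at every closed point of $f^{-1}(V_\lambda)$, where $a>0$ is independent of $\lambda$.

Fix an integer $l\ge d/a$. By Proposition \ref{prop:tau}(1), the zero locus of $\tau(lG_\lambda)$ contains $f^{-1}(V_\lambda)$. It therefore has an irreducible component $Z_\lambda$ on which $D_\lambda$ is not nef, and $\mult_{Z_\lambda}G_\lambda\ge1/l$. By Proposition \ref{prop:tau}(2), this zero locus is cut out by sections of a very ample divisor independent of $\lambda$. By B\'ezout's theorem the $Z_\lambda$ have bounded degree, so they come from a bad subvariety $Z\subsetneq Y$.

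Let $\tilde Y\to Y$ be a resolution of the blow-up of $Z$, and let $E\subset\tilde Y$ be the prime divisor computing $\mult_Z$. Then $2mD_\lambda+2\eps_\lambda H_\lambda-E_\lambda/l$ is pseudo-effective on $\tilde Y_\lambda$. By Lemma \ref{lem:psef}(2), $D-bE$ is pseudo-effective for $b=1/(2ml)$. Thus $D+B-bE$ is big, which gives $G$.
\end{proof}

\section{The case of log canonical centers}

Throughout this section, $X$ is a $\Q$-factorial klt projective variety of dimension $n$ over an arithmetic field $\Omega$. We fix a nef Cartier divisor $D$ and a very ample divisor $H$ on $X$.

\begin{defn}\label{def:adm}
An \textit{admissible sequence of dimension $d$} is a sequence $(\Delta_i,W_i)_{i\in\N}$ of effective $\Q$-divisors and $d$-dimensional subvarieties of $X$ such that:
\begin{enumerate}[label=$(\arabic*)$]
\item $K_X+\Delta_i\equiv c_iD+A_i$, where the rational numbers $c_i\ge0$ are bounded and the $A_i$ are ample $\Q$-divisors tending to zero in $N^1(X)_\R$;
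\item $\Nlc(X,\Delta_i)$ is good;
\item $W_i$ is bad, and it is either $X$ or an lc center of $(X,\Delta_i)$.
\end{enumerate}
\end{defn}

We aim to prove the following proposition.

\begin{prop}\label{prop:none}
There is no admissible sequence.
\end{prop}

We need three auxiliary results, in which an admissible sequence is fixed.

\begin{lem}
The degrees of the $W_i$ are bounded.
\end{lem}

\begin{proof}
We may assume that $W_i\ne X$. Let $G$ be a general hypersurface section of large degree containing $W_i$, and put $\Delta'=(1-\delta)\Delta_i+\delta'G$ with $0<\delta\ll\delta'\ll1$. Then
\[
W_i\subset\Nklt(X,\Delta')\subset W_i\cup\Nlc(X,\Delta_i),
\]
so $W_i$ is a component of $\Nklt(X,\Delta')$. The classes $K_X+\Delta'$ can be kept in a bounded set. By Nadel vanishing and Castelnuovo--Mumford regularity, $\sJ(X,\Delta')\otimes\sO_X(lH)$ is globally generated for some $l$ independent of $i$. We conclude by B\'ezout's theorem.
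\end{proof}

Hence the $W_i$ come from a bad subvariety $W\subset X_{\Omega^*}$.

\begin{prop}\label{prop:base}
Over $\Omega^*$ there are a resolution $W'\to W$, a surjective morphism $W'\to T$ onto a klt projective variety, a nef Cartier divisor $D_T$ on $T$, and an integer $m\ge2n+2$ such that:
\begin{enumerate}[label=$(\arabic*)$]
\item the pullbacks of $D$ and $D_T$ to $W'$ are linearly equivalent;
\item $mD_T+K_T$ and $mD_T-K_T$ are pseudo-effective.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an integer $m\ge2n+2$ with $m\ge c_i$ for all $i$.

\textbf{Step 1 (Construction of $T$).} Consider resolutions $W'\to W$ with a surjective morphism $g\colon W'\to Y$ onto a smooth projective variety such that $D\sim g^*D_Y$ for a Cartier divisor $D_Y$. The identity of a resolution is one example. Choose $g$ with $\dim Y$ minimal. Then $D_Y$ is nef and $Y$ is bad. By Lemma \ref{lem:mmp}(1) and minimality, $K_Y+mD_Y$ is pseudo-effective.

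Put $N=N_\sigma(K_Y+mD_Y)$, and let $Y\dashrightarrow T$ be given by Lemma \ref{lem:mmp}(2). Then $mD_T+K_T$ is pseudo-effective. As $N$ is contracted, it suffices to prove that
\begin{equation}\label{eq:goal}
mD_Y-K_Y+N\quad\text{is pseudo-effective.}
\end{equation}
We can then replace $W'$ by a higher model that maps to $T$.

Fix an ample divisor $H_Y$ on $Y$. Since $H$ is big on $W'$, there is an integer $C>0$ with $CH-H_Y\sim_\Q R\ge0$ on $W'$. Let $\delta>0$ be rational. By \cite{BCHM10} there is a resolution $\rho\colon Y_\delta\to Y$ with
\[
\rho^*(K_Y+mD_Y+\delta H_Y)=P_\delta+N_\delta,
\]
where $P_\delta$ is semi-ample, $N_\delta\ge0$, and $\rho_*N_\delta=N_\sigma(K_Y+mD_Y+\delta H_Y)\le N$. Let $W_\delta\to W'$ be a resolution that maps to $Y_\delta$.

\textbf{Step 2 (Weak positivity).} We show that
\begin{equation}\label{eq:delta}
2mD+C\delta H-P_\delta\quad\text{is pseudo-effective on }W_\delta.
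\end{equation}
We use Lemma \ref{lem:psef}(2), with $\Omega^*$ regarded as an ultrapower of $\Omega$. It suffices to show that, for almost all $i$, the divisor in \eqref{eq:delta} becomes pseudo-effective on $(W_\delta)_i$ after adding $A_i$. For the rest of this step we work over $\Omega$, and we omit the index $i$ from the objects of Step 1.

We first find a projective pair $(S,B)$ and a surjective morphism $S\to W_i$ such that $K_S+B$ is the pullback of $K_X+\Delta_i$ and $\Nlc(S,B)$ maps into $\Nlc(X,\Delta_i)$. If $W_i=X$, we take $(X,\Delta_i)$ itself. Otherwise we take a dlt blow-up $(\tilde X,\tilde\Delta)$ of $(X,\Delta_i)$, as in \cite[Theorem 10.4]{Fuj11}. Here $\tilde X$ is $\Q$-factorial, the crepant boundary $\tilde\Delta$ is effective, and truncating its coefficients at $1$ gives a dlt pair. Some stratum $S$ of the coefficient one part of $\tilde\Delta$ maps onto $W_i$. It is not contained in a component of coefficient greater than $1$, and adjunction gives $B$.

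By flattening \cite[Lemma 7.3]{Vie83}, there are a resolution $Y'\to Y_\delta$ and a log resolution $u\colon\tilde S\to S$ with a morphism $h\colon\tilde S\to Y'$ having the following property: every prime divisor whose image in $Y'$ has codimension at least two is $u$-exceptional. We may assume that $h$ factors through a resolution of $W_\delta$. Write
\[
K_{\tilde S}+\tilde B=u^*(K_S+B)+E,
\]
where $\tilde B,E\ge0$ have no common component and $E$ is $u$-exceptional.

A component of $\tilde B$ with coefficient greater than $1$ maps into the good set $\Nlc(X,\Delta_i)$. It therefore cannot dominate the bad variety $Y'$. So if $\tilde B^h$ denotes the horizontal part of $\tilde B$, the pair $(\tilde S,\tilde B^h)$ is lc. Since $K_X+\Delta_i$ is ample, a multiple of $K_{\tilde S}+\tilde B^h$ has a nonzero section on the generic fiber of $h$. Hence $h_*\sO_{\tilde S}(l(K_{\tilde S/Y'}+\tilde B^h))$ is nonzero for divisible $l$. It is weakly positive by the twisted weak positivity theorem for lc pairs \cite[Theorem 1.1]{Fuj17}. Thus, for every ample $\Q$-divisor $A'$ on $Y'$, there is a $u$-exceptional $E'\ge0$ such that
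\[
K_{\tilde S/Y'}+\tilde B^h+h^*A'+E'
\]
is $\Q$-linearly equivalent to an effective divisor.

Now $K_{Y'}-K_Y$ is effective, and $H$ is big on every resolution of $W_\delta$. Taking $A'$ small, we see that for every rational $\eps>0$ there is a $u$-exceptional $E''$ such that
\[
u^*(K_S+B+\eps H)-K_Y+E''
\]
is $\Q$-linearly equivalent to an effective divisor. Adding the pullback of $N_\delta+\delta R$, we find $G\ge0$ with
\[
G-E''\sim_\Q u^*\bigl(K_S+B+mD+(C\delta+\eps)H\bigr)-P_\delta.
\]
As $P_\delta$ is nef and $u_*(G-E'')\ge0$, the negativity lemma gives $G-E''\ge0$. Letting $\eps\to0$, we conclude that $(c_i+m)D+A_i+C\delta H-P_\delta$ is pseudo-effective on $\tilde S$, and hence on $W_\delta$. Since $c_i\le m$ and $D$ is nef, \eqref{eq:delta} follows.

\textbf{Step 3 (Passing to the limit).} We return to $\Omega^*$. Let $H'$ be ample on $W'$, let $r=\dim W-\dim Y$, and let $e>0$ be the $H'$-degree of the generic fiber of $g$. Intersect \eqref{eq:delta} with $H'^r$ and push forward to $Y$. This shows that
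\[
e\,(mD_Y-K_Y-\delta H_Y+\rho_*N_\delta)+C\delta\,g_*(H\cdot H'^r)
\]
is pseudo-effective. Since $\rho_*N_\delta\le N$, letting $\delta\to0$ proves \eqref{eq:goal}.
\end{proof}

\begin{lem}\label{lem:section}
Suppose that no $W_i$ properly contains a bad lc center of $(X,\Delta_i)$. Then there are a bad subvariety $Z\subsetneq W$ and a rational $b>0$ with the following property. For every rational $\eps>0$ and every sufficiently divisible $l$, some section of $l(D+\eps H)$ on $X_{\Omega^*}$ is nonzero on $W$ and lies in $I_W+I_Z^{lb}$ at the generic point of $Z$.
\end{lem}

\begin{proof}
Take $W'\to T$ as in Proposition \ref{prop:base}. We may assume that it factors through a resolution $Y\to T$. Since $T$ is bad, Proposition \ref{prop:bad} gives a bad subvariety of $Y$ and a constant $b_0>0$. Let $Z'\subsetneq W'$ be a bad component of the preimage of that subvariety, and let $Z\subsetneq W$ be the image of $Z'$.

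Since $H$ is big on $W'$, for each rational $\eps>0$ the divisor $D+\frac{\eps}{2}H$ is $\Q$-linearly equivalent on $W'$ to an effective divisor with multiplicity at least $b_0$ along $Z'$. This gives sections on the normalization of $W$. Multiplying by a fixed nonzero section of a twist of the conductor ideal, we obtain, for divisible $l$, a nonzero section $s$ of $l(D+\eps H)$ on $W$ with $\ord_{Z'}(s)\ge lb_0$.

For almost all $i$ the subvariety $Z_i$ is bad. So it lies neither in $\Nlc(X,\Delta_i)$ nor in an lc center properly contained in $W_i$. Near the generic point of $Z_i$, therefore, $W_i$ is either $X$ or a minimal lc center of an lc pair. It is thus normal there \cite[Theorem 9.1]{Fuj11}, and so $\sO_{W,Z}$ is normal.

Izumi's theorem \cite{Ree89} gives a constant $C$ such that $\ord_{Z'}\le C\ord_\m$ on the local ring $(\sO_{W,Z},\m)$. Take a rational $b$ with $0<b\le b_0/C$. Then $s\in\m^{lb}$. Since $D+\eps H$ is ample, $s$ lifts to $X_{\Omega^*}$ when $l$ is large.
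\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:none}]
Suppose that $(\Delta_i,W_i)$ is an admissible sequence of minimal dimension $d$. By minimality, only finitely many $W_i$ properly contain a bad lc center, and we discard these. Take $Z$ and $b$ from Lemma \ref{lem:section}, and put $\theta=(n+1)/b$.

For each $\eps$, the section given by that lemma induces sections on $X$ for almost all $i$. After passing to a subsequence, we thus have bad subvarieties $Z_i\subsetneq W_i$, positive rational numbers $\eps_i\to0$, integers $l_i>\theta$, and sections $s_i$ of $L_i=l_i(D+\eps_iH)$ such that:
\begin{itemize}
\item $s_i$ is nonzero on $W_i$ and lies in $I_{W_i}+I_{Z_i}^{l_ib}$ at the generic point of $Z_i$;
\item $I_{W_i}\otimes\sO_X(L_i)$ is globally generated.
\end{itemize}
The linear system spanned by $s_i$ and $H^0(I_{W_i}\otimes\sO_X(L_i))$ has base locus $B_i\subsetneq W_i$. Let $l_iG_i$ be a general member. For a small rational $\delta_i>0$, put
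\[
\Delta_i(t)=(1-\delta_i)\Delta_i+tG_i\qquad(0\le t\le\theta).
\]
Since $X$ is klt and $\theta/l_i<1$, Bertini's theorem gives
\begin{equation}\label{eq:nklt}
\Nklt(X,\Delta_i(0))\subset\Nlc(X,\Delta_i),\qquad
\Nklt(X,\Delta_i(t))\subset\Nlc(X,\Delta_i)\cup B_i.
\end{equation}

\begin{cln}
If $\delta_i$ is small enough, then $Z_i\subset\Nklt(X,\Delta_i(\theta))$.
\end{cln}

To see this, we omit $i$ and work at the generic point of $Z$. If $W=X$, then $\sJ(\Delta(\theta))\subset\sJ(I_Z^{n+1})$, which is nontrivial by Skoda's theorem. Otherwise, the summation formula for multiplier ideals (\cite{Tak06}, \cite{JM08}) gives
\[
\sJ(\Delta(\theta))\subset\sJ\bigl(\Delta(0),(I_W+I_Z^{lb})^{\theta/l}\bigr)
=\sum_{\alpha+\beta=\theta/l}\sJ\bigl(\Delta(0),I_W^{\alpha}I_Z^{lb\beta}\bigr).
\]
A summand with $lb\beta\ge n$ is nontrivial by Skoda's theorem. In every other summand $\alpha>1/(lb)$. Let $F$ be a divisor with center $W$ and log discrepancy zero for $(X,\Delta)$. Its log discrepancy for $(X,\Delta(0),I_W^\alpha)$ is at most $\delta\ord_F\Delta-1/(lb)$, which is negative for small $\delta$. So these summands are contained in $I_W\subset I_Z$, and the claim follows.

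As $t$ increases, $\Nklt(X,\Delta_i(t))$ jumps at finitely many rational values. It is good for $t=0$ by \eqref{eq:nklt}, and bad for $t=\theta$ by the claim. Let $t_i$ be the least value for which it is bad, and put $\Delta_i'=\Delta_i(t_i)$. The set $\Nlc(X,\Delta'_i)$ is contained in the non-klt locus for a slightly smaller $t$, so it is good.

A bad component $W'_i$ of $\Nklt(X,\Delta_i')$ is therefore an lc center. By \eqref{eq:nklt} it lies in $B_i$, so $\dim W_i'<d$. Moreover,
\[
K_X+\Delta_i'\equiv(c_i+t_i)D+(A_i-\delta_i\Delta_i+t_i\eps_iH).
\]
Here $t_i\le\theta$. If the $\delta_i$ are small enough, the last term is ample and tends to zero. So a subsequence of $(\Delta'_i,W'_i)$ is admissible of dimension less than $d$, a contradiction.
\end{proof}

\section{Proof of the Main Theorems}

\subsection{The nef case}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that $D_\mu$ fails to be nef for a dense set of closed points. After base change to the associated arithmetic field, $X$ is bad. Passing to a dlt blow-up, we may assume that $X$ is $\Q$-factorial and klt. We may also assume that $D$ is Cartier and that $c$ is an integer.

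Let $H$ be very ample. The divisor $cD-(K_X+\Delta)+\frac1iH$ is ample. It is therefore $\Q$-linearly equivalent to some $G_i\ge0$ with $(X,\Delta+G_i)$ lc. Then $(\Delta+G_i,X)_{i\ge1}$ is an admissible sequence, contrary to Proposition \ref{prop:none}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Apply Theorem \ref{thmA} to $D=-(K_X+\Delta)$ with $c=0$, and let $n=\dim X$. Over a dense open set $U$, the divisor $D_\mu$ is nef and $D_\mu^n=D^n$. A nef divisor is big exactly when its top self-intersection is positive, so (1) and (2) are equivalent.

For the last assertion, $X_\mu$ is klt and $-K_{X_\mu}$ is big for a dense set of $\mu$. Discrepancies on a log resolution are preserved by general reduction, so $X$ is klt. Hence $-K_X$ is big by the first assertion.
\end{proof}

\subsection{The case of a Zariski decomposition}

In this subsection we work over the arithmetic field attached to the dense set in Theorem \ref{thmC}. We start with two lemmas.

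\begin{lem}\label{lem:sigma}
Let $Y$ be a smooth projective variety of dimension $n$, $M$ a $\Q$-divisor, and $E_1,\dots,E_r$ prime divisors on $Y$. Let $\psi_\lambda$ be rational combinations of the $E_{j,\lambda}$ with bounded coefficients, and let $\psi$ be their limit. Suppose that $M_\lambda+\psi_\lambda\sim_\Q G_\lambda\ge0$, where $G_\lambda$ contains no $E_{j,\lambda}$. Then $M+\psi$ is pseudo-effective and $\sigma_{E_j}(M+\psi)=0$ for all $j$.
\end{lem}

\begin{proof}
Choose a very ample $H$ such that $L_l-l(M+\psi)$ is ample for all $l\ge1$, where $L_l=\lfloor l(M+\psi)\rfloor+H$. For fixed $l$, the divisor $L_{l,\lambda}-lG_\lambda$ is ample for almost all $\lambda$. By Proposition \ref{prop:tau}, the linear system $|K_Y+L_l+nH|$ is nonempty and has no $E_j$ as a fixed component. This holds on almost all $Y_\lambda$, and hence on $Y$. Divide by $l$, let $l\to\infty$, and use lower semicontinuity.
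\end{proof}

Let $n=\dim X$, and let $M=f^*(-K_X)=P+N$ be the given decomposition on $Y$. Let $E_1,\dots,E_r$ be the components of $\Supp N\cup\Exc f$. Write
\[
K_Y+\Delta_Y=f^*K_X,\qquad\Gamma=\Delta_Y+N,
\]
so that $K_Y+\Gamma=-P$.

Given effective divisors $G_\lambda\sim_\Q-K_{X_\lambda}$, write $f^*G_\lambda=N'_\lambda+G'_\lambda$, where $N'_\lambda$ is the part supported on the $E_{j,\lambda}$. The coefficients of $N'_\lambda$ are bounded, because the degree of $f^*G_\lambda$ is fixed. Lemma \ref{lem:sigma} and subadditivity give
\begin{equation}\label{eq:lim}
N\le\lim N'_\lambda.
\end{equation}
Since $X_\lambda$ is of Fano type, we can choose $G_\lambda$ so that
\begin{equation}\label{eq:klt}
\text{all coefficients of }\Delta_{Y,\lambda}+N'_\lambda\text{ are less than }1.
\end{equation}
Hence all coefficients of $\Gamma$ are at most $1$.

The next lemma uses a $P$-trivial minimal model program, as in \cite{BH14} and \cite{Jan24}, together with Shokurov's argument for the rationality of polytopes of boundaries.

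\begin{lem}\label{lem:model}
The divisor $P$ has rational coefficients. There is a birational contraction $Y\dashrightarrow X'$ onto a $\Q$-factorial klt projective variety which contracts exactly those $E_j$ whose coefficient in $\Gamma$ is less than $1$. The pushforward $P'$ has the same pullback as $P$ to a common resolution. Moreover, $P_\lambda$ and $P'_\lambda$ are nef for almost all $\lambda$.
\end{lem}

\begin{proof}
Define a $\Q$-divisor $\Theta$ as follows. If $E_j$ has coefficient $\gamma_j=1$ in $\Gamma$, give it coefficient $1$. Otherwise give it a coefficient in $(\max\{\gamma_j,0\},1)$. Then $F=\Theta-\Gamma\ge0$ and $K_Y+\Theta=F-P$.

Write $P=P_0+\sum t_i\eta_i$, where $1,t_1,t_2,\dots$ are linearly independent over $\Q$, and $P_0$ and the $\eta_i$ are $\Q$-divisors. We can take the $\eta_i$ supported on the components of $N$ with irrational coefficient. These components do not lie in $\lfloor\Theta\rfloor$. After rescaling the $\eta_i$, all pairs $(Y,\Theta\pm\eta_i\pm\eta_j)$ are therefore lc. Note that a $P$-trivial curve is trivial for $P_0$ and for every $\eta_i$.

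\begin{cln}
There is $a>1$ with the following property. Let $Y'$ be obtained from $Y$ by $P$-trivial steps of a $(K_Y+\Theta)$-MMP, and let $\eta\in\{0,\pm\eta_i\}$. Then every $(K_{Y'}+\Theta+\eta+aP)$-negative extremal ray is $P$-trivial.
\end{cln}

Indeed, these steps keep $P$ nef, keep the above pairs lc, and do not increase the Cartier indices of $P_0$ and the $\eta_i$. The ray is $(K_{Y'}+\Theta+\eta)$-negative, so it contains a curve. Let $C$ be such a curve of minimal degree. The cone theorem for lc pairs \cite[Theorem 1.1]{Fuj11} gives
\[
(K_{Y'}+\Theta+\eta\pm\eta_j)\cdot C\ge-2n,\qquad-2n\le(K_{Y'}+\Theta+\eta)\cdot C<-aP\cdot C.
\]
Thus $|\eta_j\cdot C|\le2n$ and $0\le P\cdot C\le2n/a$. The numbers $P_0\cdot C$ and $\eta_j\cdot C$ are bounded and have bounded denominators. So $P\cdot C$ lies in a finite set independent of $Y'$ and $a$, and it vanishes if $a$ is large. This proves the claim.

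Run an MMP with ample scaling for $K_Y+\Theta+aP=(a-1)P+F$. By the claim, all its steps are $P$-trivial. Since $N_\sigma((a-1)P+F)=F$, finitely many steps contract exactly the components of $F$, by \cite{BCHM10}. We reach a model $X'$ on which $(X',\Theta')$ is dlt and $-(K_{X'}+\Theta')=P'$.

On $X'$ we have $K_{X'}+\Theta'\pm\eta_i+aP'=(a-1)P'\pm\eta_i$. By the claim, an extremal ray negative for this divisor would be trivial for both $P'$ and $\eta_i$. Hence the divisor is nef. It follows that $P\pm s\eta_i$ is nef on $Y$ for small $s>0$. Then $N=N_\sigma(M)\le N\mp s\eta_i$, so $\eta_i=0$. Thus $P$ is rational, and Theorem \ref{thmA} applied to $(X',\Theta')$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Put $\nu=\nu(P)$. The divisor $M_\lambda$ is big for almost all $\lambda$. If $P$ is big, then $P^{n-1}\cdot N=0$ by the orthogonality theorem \cite[Section 4]{BDPP13}. In that case $\nu(P|_E)\le n-2$ for every component $E$ of $N$, which proves the last sentence of (1).

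\textbf{Step 1 (Bigness in case (1)).} Suppose that $\nu<n$, and let $H'$ be ample on $X'$. The pushforward $M'$ of $M$ is the sum of $P'$ and a divisor whose components $E$ satisfy $\nu(P'|_E)<\nu$. Hence
\[
M'\cdot P'^{\nu}\cdot H'^{n-\nu-1}=0.
\]
On the other hand, $M'_\lambda$ is big and $P'_\lambda$ is nef of numerical dimension $\nu$. So this number is positive, a contradiction.

\textbf{Step 2 (Bigness in case (2)).} Suppose first that $\nu=0$. Then $N_\lambda$ is big. Subtracting the fixed part from a large multiple of $N_\lambda$ gives a nonzero effective divisor, supported on $N_\lambda$, whose linear system has no fixed component. Normalize the sum of its coefficients to $1$ and pass to the limit. By Lemma \ref{lem:sigma}, we get a nonzero effective $\psi$ supported on $N$ with $N_\sigma(\psi)=0$. But $P\equiv0$, so $N_\sigma(\psi)=N_\sigma(P+\psi)=\psi$, a contradiction. Thus $\nu\ge1$.

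Next we show that $X'_\lambda$ is globally $F$-regular. Let $E$ be a divisor on $X'$ which is exceptional over $X$. It has coefficient $1$ in $\Gamma$. By \eqref{eq:lim}, for almost all $\lambda$, every effective $G\sim_\Q-K_{X_\lambda}$ satisfies $\mult_{E_\lambda}(\Delta_{Y,\lambda}+f^*G)\ge1/2$.

Let $B'$ be an effective divisor on $X'_\lambda$, and let $B$ be its transform on $X_\lambda$. A splitting of $\sO\to F^e_*\sO(B)$ corresponds to a divisor $(p^e-1)G\ge B$ with $G\sim_\Q-K_{X_\lambda}$. Regard the splitting as a map on the function field. Its divisor on $X'_\lambda$ is the pushforward of $(p^e-1)(\Delta_{Y,\lambda}+f^*G)$, which is at least $B'$ when $e$ is large. So it splits $\sO\to F^e_*\sO(B')$, as required.

Apply Lemma \ref{lem:mmp}(1) repeatedly to $X'$ and a Cartier multiple of $P'$. We reach a klt variety $T$ on which $P'$ descends to a nef divisor $P_T$, and $K_T+mP_T$ is pseudo-effective for some $m$. The variety $T_\lambda$ is globally $F$-regular, so $-K_{T_\lambda}$ is big. By Lemma \ref{lem:psef}(1), $P_{T,\lambda}$ is big. It is also nef, so $P_T$ is big and $\dim T=\nu$.

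For the rest of this step, replace $Y$ by a higher model that maps to $T$. A general fiber $Q$ has dimension $n-\nu\le2$. By upper semicontinuity, $M_\lambda$ is big on $Q_\lambda$, and hence so is $N_\lambda$. Bigness of an effective divisor on a smooth curve or surface is determined by its degree or by the intersection matrix of its components. Therefore $N$ is big over $T$. Since $P_T$ is big and $N\ge0$, the divisor $M=P+N$ is big, and so is $P$.

\textbf{Step 3 (Singularities).} In both cases $P$ is now big. Suppose that some coefficient of $\Gamma$ equals $1$. Fix $\lambda$ such that $P_\lambda$ is nef and the intersection numbers below are preserved, and choose $G_\lambda$ as in \eqref{eq:klt}. Write $N_\lambda-N'_\lambda=\psi^+-\psi^-$, with $\psi^\pm\ge0$ having no common component. Then $0\ne\psi^+\le N_\lambda$ and
\[
G'_\lambda\sim_\Q P_\lambda+\psi^+-\psi^-.
\]

Let $j\le n-2$ be the largest value of $\nu(P_\lambda|_E)$ among the components $E$ of $\psi^+$. For an ample divisor $H$, put
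\[
q(\alpha,\beta)=\alpha\cdot\beta\cdot P_\lambda^j\cdot H^{n-j-2}.
\]
Then $q(P_\lambda,P_\lambda)>0$, $q(P_\lambda,\psi^+)=0$ and $q(H,\psi^+)>0$. As $P_\lambda$ is nef and $\psi^+$ has no component in common with $G'_\lambda+\psi^-$, we also have
\[
q(\psi^+,\psi^+)=q(G'_\lambda+\psi^-,\psi^+)\ge0.
\]
By the Hodge index theorem, $q$ is negative semi-definite on the orthogonal complement of $P_\lambda$. Hence $\psi^+$ lies in the kernel of $q$, contradicting $q(H,\psi^+)>0$.

Thus all coefficients of $\Gamma$ are less than $1$, and $-(K_Y+\Gamma)=P$ is nef and big. These statements hold over $k$ as well. Choose $0\le G\sim_\Q P$ such that $(Y,\Gamma+G)$ is sub-klt. Then $B=f_*(\Gamma+G)$ is effective and big, $(X,B)$ is klt, and $K_X+B\sim_\Q0$. Hence $X$ is of Fano type.
\end{proof}

\begin{rem}
Theorem \ref{thmB} can be combined with the existence of minimal models for generalized lc $\Q$-pairs, announced in \cite{OAI26} and not used above. Let $(X,\Delta)$ be a projective klt pair with $D=-(K_X+\Delta)$ nef, and suppose only that $-K_{X_\mu}$ is big for a dense set of $\mu$. Granting that result, $X$ is of Fano type.

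Indeed, we may assume that $X$ is $\Q$-factorial. For small $\eps>0$, the divisor $-\eps K_X=K_X+(1+\eps)\Delta+(1+\eps)D$ is the pseudo-effective adjoint divisor of a generalized klt pair. On a minimal model, the anti-canonical divisor is nef, and it is big by Theorem \ref{thmB}. So $-K_X\sim_\Q H+E$ with $H$ ample and $E\ge0$. For small $\delta>0$, the pair $(X,(1-\delta)\Delta+\delta E)$ is klt with ample anti-log canonical divisor.
\end{rem}

\begin{rem}\label{rem:open}
By Theorem \ref{thmC}, Conjecture \ref{conj} for $\Q$-Gorenstein threefolds is equivalent to the existence of a birational Zariski decomposition of $-K_X$ on every such threefold of globally $F$-regular type. We do not prove that this decomposition exists. Our method needs a nef Cartier divisor on a fixed model, because the last line of the proof of Lemma \ref{lem:length} uses the integrality of its degrees on curves.
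\end{rem}

\end{document}
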